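# Scale invariance and the phase transition of spatial preferential attachment networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the age-dependent random connection model and the growing network of which it is the local limit. Let $d\ge2$, and exclude one borderline decay exponent of the profile function. We prove that there is no percolation at criticality. Throughout the supercritical phase the giant component is unique, is a small world, and survives deletion of the oldest vertices. For $d=1$ with the indicator profile we prove that the transition is discontinuous. This establishes a conjecture of Fountoulakis and Müller on hyperbolic random graphs, and shows that the critical value of rainbow percolation is exactly $2$.

## 1. Introduction

### 1.1 The model

Fix $d\ge1$, $\gamma\in(0,1)$ and $\beta>0$. Let $\varphi:[0,\infty)\to[0,1]$ be nonincreasing and integrable, with $p_0:=\varphi(r_0)>0$ for some $r_0>0$. Put $g(s,u)=(s\wedge u)^\gamma(s\vee u)^{1-\gamma}$.

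The vertices of the graph $\mathbb G$ form a unit Poisson process on $\mathbb R^d\times(0,\infty)$. A vertex $(x,s)$ has position $x$ and birth time $s$, and smaller $s$ means older. Vertices are joined independently with probability
$$p\big((x,s),(y,u)\big)=\varphi\big(g(s,u)|x-y|^d/\beta\big).$$
Write $\mathbb G[W]$ for the subgraph induced on a region $W$, and $\mathbb G(a,b]=\mathbb G[\mathbb R^d\times(a,b]]$.

The *age-dependent random connection model* of Gracar, Grauer, Lüchtrath and Mörters [1] is $\mathbb G(0,1]$. The same construction on the unit torus, with birth times in $(0,t]$, is their *age-based spatial preferential attachment network* $G_t$.

Let $\theta(\beta)$ be the probability that a vertex added at the origin, with birth time uniform on $(0,1]$, joins an infinite component of $\mathbb G(0,1]$. Let $\beta_c=\inf\{\beta:\theta(\beta)>0\}$.

Set $\delta_*=\max\{2,1/(1-\gamma)\}$. We use two alternative hypotheses.

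- **(S)** Strong decay: $\varphi(r)=O(r^{-\delta})$ for some $\delta>\delta_*$.
- **(W)** Weak decay: $\varphi(r)\ge cr^{-\delta}$ for all large $r$, for some $\delta<\delta_*$.

The profiles considered in [1] are regularly varying with an index $-\delta$, or decay faster than every power. Each of them satisfies (S) or (W) unless $\delta=\delta_*$.

### 1.2 Previous results

The paper [1] identifies the local limit, degrees and clustering of $G_t$. It leaves open robustness, the small-world property and vulnerability to targeted attack.

- **Robustness.** One has $\beta_c=0$ if $\gamma>\delta/(\delta+1)$, and $\beta_c>0$ if $\gamma<\delta/(\delta+1)$ [2]. Distances are doubly logarithmic in the first case and not in the second [3].
- **Weak decay.** Mönch [4] proved continuity of the percolation probability and a truncation property. Jorritsma, Komjáthy and Mitsche [5] proved a law of large numbers for the giant. These results rely on an abundance of long edges, which is absent under (S).
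- **Dimension one.** Finiteness of $\beta_c$ was proved in [6] and by Gracar and Lees [7]. For $\gamma=0$ and $\varphi=\mathbf 1_{[0,1]}$ ("rainbow percolation"), [7] proves $\beta_c\in[1,31]$, estimates $\beta_c\approx2$ numerically, and leaves open whether $\theta$ jumps.
- **Hyperbolic random graphs.** Fountoulakis and Müller [8] showed that at degree exponent $3$ the giant has a limiting density $c(1,\nu)$, with a threshold $\nu_{\rm crit}$. They conjectured that $c(1,\nu_{\rm crit})>0$.

The recent theorems on absence of critical percolation [9] concern independent edges on a fixed vertex set. We do not use them.

### 1.3 New results

**Theorem 1.** Let $d\ge1$, assume (S) or (W), and suppose $\theta(\beta)>0$. For every connected open $U\subset\mathbb R^d$ and every $a\ge0$, the graph $\mathbb G[U\times(a,\infty)]$ is almost surely connected.

The hypothesis is $\theta(\beta)>0$, not $\beta>\beta_c$. So the theorem gives a finite-size criterion with no increase of $\beta$.

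Let $C_1$ and $C_2$ denote the two largest components of a graph. Let $G_t^\varepsilon$ be $G_t$ with the vertices born before $\varepsilon t$ deleted. "Whp" means with probability tending to one as $t\to\infty$.

**Theorem 2.** Let $d\ge2$ and assume (S) or (W).

**(a)** The function $\theta$ is continuous on $(0,\infty)$. In particular, $\theta(\beta_c)=0$ if $\beta_c>0$.

**(b)** For every $\beta$, $|C_1(G_t)|/t\to\theta(\beta)$ and $|C_2(G_t)|/t\to0$ in probability.

**(c)** $\lim_{\varepsilon\downarrow0}\limsup_{t\to\infty}\mathbb E\big||C_1(G_t^\varepsilon)|/t-\theta(\beta)\big|=0$.

**(d)** Let $\beta>\beta_c$, and let $D_t$ be the graph distance between two uniform vertices of $C_1(G_t)$. Then $D_t\le C\log t$ whp. If $\varphi(r)=O(r^{-\delta})$ with $\delta>1$ and $\gamma<\delta/(\delta+1)$, then also $D_t\ge c\log t$ whp. Under (S), $D_t/\log t$ converges in probability to a constant in $(0,\infty)$.

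To my knowledge, all four parts are new under (S) as statements about the whole supercritical phase, and (d) is new in the whole non-robust regime.

**Theorem 3.** Let $d=1$, $\gamma\in[0,1)$ and $\varphi=\mathbf 1_{[0,1]}$. Let $\pi(T)$ be the probability that no edge of $\mathbb G(1,T]$ passes over the origin. Then $\pi(T)\asymp T^{-\alpha(\beta)}$ for a continuous function $\alpha$, and
$$\theta(\beta)>0\iff\alpha(\beta)\ge1 .$$
In particular $0<\beta_c<\infty$ and $\theta(\beta_c)>0$. For $\gamma>0$, conclusion (b) holds for every $\beta$, including $\beta_c$. For $\gamma=0$ one has $\alpha+\sqrt\alpha=\beta$, so $\beta_c=2$.

**Corollary 4.** The conjecture of Fountoulakis and Müller holds: $c(1,\nu_{\rm crit})>0$.

*Proof.* In [8], $c(1,\nu)$ is the percolation probability of a typical vertex in the following graph. Vertices are Poisson with intensity $\lambda e^{-y}$ on $\mathbb R\times(0,\infty)$, where $\lambda$ is a fixed multiple of $\nu$. They are joined when $|x-x'|<e^{(y+y')/2}$. The map $(x,y)\mapsto(\lambda x,e^{-y})$ turns this graph into the model of Theorem 3 with $\gamma=\frac12$ and $\beta=\lambda$. ∎

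We do not treat the index $\delta=\delta_*$. In dimension one, we do not treat the order of the transition for other profiles, or upper bounds on distances.

## 2. Preliminaries

We use the Mecke formula, the Harris–FKG inequality and ergodicity under translations. We also use that an irreducible stationary marked random connection model has at most one infinite component [10]. Ours is irreducible because $\varphi>0$ near $0$.

The probability $p$ is nonincreasing in both birth times, and the law of $\mathbb G$ is invariant under the **scaling**
$$(x,s)\mapsto(rx,r^{-d}s).$$
We call $\rho(x,s)=s^{-1/d}$ the *scale* of a vertex.

*Added* vertices receive independent edges by the usual rule, and are not counted as part of $\mathbb G[W]$. We write "$z\leftrightarrow A$ via $W$" if some component of $\mathbb G[W]$ contains a neighbour of $z$ and a neighbour of the set $A$. Put $p(z,A)=1-\prod_{a\in A}(1-p(z,a))$.

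**Zero–one law.** Fix an added vertex $v$ and a set $A$ of added vertices. The event that $v\leftrightarrow A$ via $U\times(a,\infty)$ for every $a$ is independent of the graph up to any finite time. It therefore has probability $0$ or $1$.

**Lemma 2.1.** Suppose $\theta>0$. Let $\mathcal C_t$ be the infinite component of $\mathbb G(0,t]$. Then $\mathcal C=\bigcup_t\mathcal C_t$ is connected and spatially unbounded, and any added vertex almost surely has a neighbour in $\mathcal C$.

*Proof.* By uniqueness, the sets $\mathcal C_t$ increase. An added vertex $(0,s)$ with $s\le1$ is joined, independently and with probability at least $p_0$, to each vertex of $\mathcal C_1$ within distance $(\beta r_0s^{-\gamma})^{1/d}$. So it has a neighbour in $\mathcal C_1$ with probability tending to one as $s\downarrow0$. Now rescale. ∎

**Lemma 2.2.** Under (S) there is $\sigma\in(0,1)$ such that the following hold almost surely for every bounded $B\subset\mathbb R^d$.

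(i) For each $\eta>0$, only finitely many edges with an endpoint in $B$ are longer than $\eta$. This remains true with an added vertex.

(ii) For all large $a$, every edge of $\mathbb G(a,\infty)$ with an endpoint in $B$ has length at most $\rho^{2\sigma}$, where $\rho$ is the scale of its older endpoint.

The same holds on the torus.

*Proof.* We have
$$\int_{|y|>\eta}p\big((0,s),(y,u)\big)\,dy\le C\min\{g(s,u)^{-1},\ g(s,u)^{-\delta}\eta^{-d(\delta-1)}\}.$$
Since $\gamma<1$ and $(1-\gamma)\delta>1$, every vertex has finitely many neighbours beyond distance $\eta$.

Take $\eta=s^{-2\sigma/d}$ and integrate over $1<s<u$. The expected number of edges of $\mathbb G(1,\infty)$ violating the bound in (ii) is at most $C\int_1^\infty s^{1-\delta+2\sigma(\delta-1)}ds$. This is finite for small $\sigma$, since $\delta>2$. Hence (ii) holds.

For (i), it remains to show that only finitely many vertices born before $a$ have a neighbour in $B\times(a,\infty)$. For a vertex $(y,s)$ far from $B$, this has probability at most $\min\{1,Cs^{-\gamma\delta}|y|^{-d\delta}\}$. The integral over $y$ is $O(s^{-\gamma})$, which is integrable at $0$. ∎

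The next lemma is the usual consequence of local convergence; compare [11].

**Lemma 2.3.** Let $\varepsilon\in[0,1)$, and add two independent uniform vertices $v,w$ to $G_t$. Then
$$\mathbb E\big[(|C_1(G_t^\varepsilon)|+|C_2(G_t^\varepsilon)|)/t-\theta\big]^+\to0,$$
$$\mathbb P(v,w\text{ are connected in }G_t^\varepsilon)\le\theta\,\mathbb E|C_1(G^\varepsilon_t)|/t+o(1).$$

*Proof.* Let $Z_n$ count the vertices of $G_t$ in components of size at least $n$. By local convergence [1, Theorem 3.1(iii)], $Z_n/t$ converges in probability, hence in $L^2$, to a constant $\theta_n$, and $\theta_n\downarrow\theta$. We have $|C_1|+|C_2|\le Z_n+2n$. By the Mecke formula, $t^2$ times the connection probability is at most
$$\mathbb E\sum_C|C|^2\le\mathbb E[|C_1|Z_n]+nt,$$
where the sum is over components of $G_t^\varepsilon$. ∎

## 3. Proof of Theorem 1

We first show that the cluster of a vertex hits every set of small positive dimension with probability bounded below, even at a slightly smaller vertex intensity. The spare intensity then provides the sprinkling that would normally require increasing $\beta$.

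### 3.1 Hitting small sets

Let $\mathbb P_\lambda$ be the law of the model with vertex intensity $\lambda$. For $a=(x,s)$ and $a'=(x',s')$ put
$$\Delta(a,a')=\max\{|x-x'|,\rho(a),\rho(a')\},\qquad \mathcal E_\epsilon(\mu)=\iint\Delta^{-\epsilon}\,d\mu\,d\mu .$$

**Lemma 3.1.** Suppose $\theta(\beta)>0$, and let $\epsilon>0$. There are $\lambda<1$, $R<\infty$ and $c>0$ with the following property. Add the vertex $o=(0,1)$ and any finite set $A\subset B(0,1)\times[1,u]$. For every probability measure $\mu$ on $A$,
$$\mathbb P_\lambda\big(o\leftrightarrow A\text{ via }B(0,R)\times(1/R,Ru)\big)\ge c/\mathcal E_\epsilon(\mu).$$

The proof is a capacity estimate in the style of Lyons [12].

*Proof.* **One step.** Fix an integer $b\ge2$ with $b^\epsilon\ge32$. Let
$$\mathcal K=\bar B(0,b\sqrt d)\times[b^{-d},2],\qquad W=B(0,b^M)\times(b^{-Md},b^{Md}).$$
For added $z,z'\in\mathcal K$, the probability that $z\leftrightarrow z'$ via $W$ increases to $1$ as $M\to\infty$, by Lemma 2.1. It is continuous in $(z,z')$, because $z\mapsto p(z,\cdot)$ is continuous in $L^1(W)$.

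By Dini's theorem we can fix an integer $M\ge1$ making this probability at least $3/4$ on $\mathcal K^2$. Since $W$ has finite volume, we can then fix $\lambda\in[\frac12,1)$ such that
$$\mathbb P_\lambda(z\leftrightarrow z'\text{ via }W)\ge\tfrac12\qquad(z,z'\in\mathcal K).\tag{1}$$

**Chains.** For $a=(x,s)\in A$, define $n=n(a)$ by $b^{nd}\le s<b^{(n+1)d}$. Put
$$D_i=(x+b^{-i}[0,1]^d)\times(b^{id},2b^{id}],\qquad W_i=B(x,b^{M-i})\times(b^{(i-M)d},b^{(i+M)d}).$$
Each $D_i$ has volume $1$.

Consider Poisson vertices $z_i\in D_i$ for $0\le i\le n$, and set $z_{-1}=o$ and $z_{n+1}=a$. For $0\le i\le n+1$, *link $i$* is the event that $z_{i-1}\leftrightarrow z_i$ via $W_i$. By scaling and (1), each link has probability at least $\frac12$ when the $z_i$ are prescribed. Let $X_a$ count the tuples $(z_0,\dots,z_n)$ for which all links are present.

Given $m\ge1$, let $Y_a$ count the tuples $(z_m,\dots,z_n)$ for which all links $i\ge m+M$ are present. Set $Y_a=1$ if $m>n$. The variable $Y_a$ depends only on the vertices in $\bar B(x,\sqrt d\,b^{-m})\times(b^{md},\infty)$, their mutual edges and their edges to $a$.

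Apply the Mecke formula, and use FKG to separate the links $i<m+M$. This gives
$$\mathbb E X_a\ge\lambda^m2^{-m-M}\,\mathbb EY_a\ge4^{-m}2^{-M}\,\mathbb EY_a.\tag{2}$$
Also $X_a\le N_aY_a$, where $N_a$ is the product of the numbers of vertices in the cells $D_i$ with $i<m$ and $i\le n$.

**Second moment.** Given $a,a'\in A$, take the least $m$ with $2\sqrt d\,b^{-m}<\Delta(a,a')$. Either the two balls above are disjoint, or one of $Y_a,Y_{a'}$ is identically $1$. Moreover, $N_aN_{a'}$ depends only on vertices born by time $b^{md}$. So the three variables $N_aN_{a'}$, $Y_a$ and $Y_{a'}$ are independent.

Each index $i<m$ contributes a factor of at most $2$ to $\mathbb E[N_aN_{a'}]$. By (2),
$$\mathbb E[X_aX_{a'}]\le32^m4^M\,\mathbb EX_a\,\mathbb EX_{a'}\le C\Delta(a,a')^{-\epsilon}\,\mathbb EX_a\,\mathbb EX_{a'}.$$
Thus $Z=\int(X_a/\mathbb EX_a)\,\mu(da)$ has mean $1$ and second moment at most $C\mathcal E_\epsilon(\mu)$. Hence $\mathbb P_\lambda(Z>0)\ge c/\mathcal E_\epsilon(\mu)$. All the regions used lie in $B(0,R)\times(1/R,Ru)$ for a suitable $R=R(b,M,d)$. ∎

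### 3.2 From independent hitting to connection

**Lemma 3.2.** Let $U$ be bounded, let $\lambda<1$, and let $v,w$ be added vertices. Let $K$ be the component of $w$ in the graph formed by $w$ and $\mathbb G[U\times(0,\infty)]$.

Let $\mathbb G'$ be an independent copy of the model with intensity $\lambda$, to which $v$ and the points of $K$ are added with fresh edges. Suppose that almost surely, for every $a$, $v\leftrightarrow K$ via $U\times(a,\infty)$ in $\mathbb G'$. Then $v$ almost surely has a neighbour in $K$ in the original graph.

The first half of the proof adapts the sprinkling argument of Häggström and Peres [13].

*Proof.* Put $W=U\times(0,t]$, and define $K_t$ like $K$ but within $W$. Let $\mathcal D_t$ be the event that $v$ has no neighbour in $K_t$. Let $N_t$ be the maximal number of disjoint paths in $\mathbb G'[W]$ from a neighbour of $v$ to a neighbour of $K_t$. By hypothesis, $N_t\to\infty$ almost surely.

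Colour each vertex of $\mathbb G[W]$ red with probability $\lambda$, and blue otherwise. Let $F$ be the component of $v$ in the graph formed by $v$ and the red vertices. Put
$$\Gamma=\int_Wp(z,F)\,p(z,K_t)\,dz .$$

*Reveal $F$ first.* Let $\Pi$ be the set of blue vertices adjacent to $F$, and define $K^-$ like $K_t$ after deleting $\Pi$. Condition on the graph without $\Pi$. Then $\Pi$ is Poisson with intensity $(1-\lambda)p(z,F)$, and its edges to vertices outside $F$ are unconditioned.

On $\mathcal D_t$, the set $K_t$ avoids $F\cup\Pi$. So $K^-=K_t$ is disjoint from $F$ and has no neighbour in $\Pi$. Therefore
$$\mathbb P(\mathcal D_t,\ \Gamma\ge L)\le e^{-(1-\lambda)L}.\tag{3}$$

*Reveal $K_t$ first.* Given $K_t$, the red vertices outside $K_t$ are Poisson with intensity $\lambda(1-p(z,K_t))$. Their mutual edges and their edges to $v$ are unconditioned. The vertices of $\mathbb G'[W]$ with no neighbour in $K_t$ have the same description.

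Let $F'$ be the component of $v$ among these latter vertices, and define $\Gamma'$ using $F'$ in place of $F$. Since $F$ avoids $K_t$ on $\mathcal D_t$, inequality (3) also holds for $\Gamma'$.

Given the original graph and $F'$, the number of vertices of $\mathbb G'[W]$ adjacent to both $K_t$ and $F'$ is Poisson with mean $\lambda\Gamma'$. This number is at least $N_t$: on each of the disjoint paths, take the first vertex adjacent to $K_t$. By Markov's inequality,
$$\mathbb P(\mathcal D_t,\ N_t\ge N)\le e^{-(1-\lambda)L}+L/N.$$
Let $t\to\infty$, then $N\to\infty$, then $L\to\infty$. ∎

### 3.3 Completion of the proof

Add vertices $v,w$ at positions $x_v\neq x_w$. Put $\ell=|x_v-x_w|$ and $U=B(x_w,2\ell)$.

**Claim.** Almost surely, $v$ and $w$ are joined by a path whose interior lies in $U\times(0,\infty)$.

The Claim implies Theorem 1. Conditioning on the event that $U\times(0,a]$ is empty, which has positive probability, lets us replace $(0,\infty)$ by $(a,\infty)$. By the Mecke formula, the statement then holds for all pairs of Poisson vertices. Positions of vertices born after $a$ are dense, so we can chain along any curve in a connected open set.

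**Proof of the Claim under (S).**

*Step 1: steering.* Fix $a$ and a small $\eta>0$. Let $B=B(x_w,\ell)$ and $B^+=B(x_w,\ell+\eta)$. Let $E$ be the event that some path from $w$, with all other vertices born after $a$, stays in $B$ until its last vertex, which lies in $B^+\setminus B$.

Let $V$ consist of $w$ and the vertices in $B\times(a,\infty)$. Condition on the graph formed by $w$ and $\mathbb G[B^+\times(a,\infty)]$. The neighbours of $V$ outside this region form a Poisson process. By Lemma 2.2(i) it is finite, so it is empty with positive probability. If it is empty and $E$ fails, the whole component of $w$ lies in $B$, contrary to Lemma 2.1. Hence $\mathbb P(E)=1$.

Cover $B^+\setminus B$ by finitely many balls of radius $2\eta$ centred on $\partial B$. For each ball, the event that such a path ends in it is increasing, and its probability does not depend on the centre. By FKG, each of these events has probability one. (This is the square-root trick, as used in [14].) So almost surely such a path ends in $B(x_v,2\eta)$.

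*Step 2: an energy bound.* Take $\lambda$ and $R$ from Lemma 3.1 with $\epsilon=\sigma/2$. Fix a small rational $r>0$.

By Step 1, for every $a$ the cluster $K$ contains a path from $w$ to $B(x_v,r/4)$ whose other vertices are born after $a$. For large $a$, Lemma 2.2 shows that its second vertex lies outside $B(x_v,r)$. It also shows that every later edge has length at most
$$\rho^{2\sigma}\le\tfrac r4(\rho/r)^\sigma,$$
where $\rho\le r$ is the scale of the older endpoint.

Rescale so that $x_v=0$ and $r=1$. For $\xi\in[\frac14,\frac12]$, let $z_\xi$ be the older endpoint of the first edge of the path that enters $B(0,\xi)$. Its distance from the origin is within $\rho(z_\xi)^\sigma/4$ of $\xi$. Hence $z_\xi\in B(0,1)\times[1,\infty)$ and
$$|\xi-\xi'|\le3\Delta(z_\xi,z_{\xi'})^\sigma .$$
Let $\mu$ be the law of $z_\xi$ for uniform $\xi$. Since $|\xi-\xi'|^{-1/2}$ is integrable, $\mathcal E_{\sigma/2}(\mu)$ is bounded by an absolute constant.

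*Step 3: conclusion.* For small $r$, the vertex $v$ is older than $(x_v,r^{-d})$, and $B(x_v,Rr)\subset U$. Given $K$, Lemma 3.1 therefore shows that $v\leftrightarrow K$ via $U\times(r^{-d}/R,\infty)$ in $\mathbb G'$, with probability bounded below uniformly in $r$. The zero–one law gives the hypothesis of Lemma 3.2, and the Claim follows. ∎

**Proof of the Claim under (W).** Choose a small $\zeta>0$ such that $\delta<2-4\zeta$ or $\delta(1-\gamma)<1-2\zeta$.

Apply Lemma 3.1 with $\epsilon=d\zeta$ to $\lceil u^\zeta\rceil$ independent uniform points of $W_u=B(0,1)\times[u,2u]$. Their empirical measure has bounded expected energy, so they are hit with probability at least $c$.

Colour the vertices as before. Let $F$ be the set of red vertices reached from $o$ by red paths in $B(0,R)\times(1/R,2Ru)$, and let $\Lambda=\int_{W_u}p(z,F)\,dz$. Given $F$, the hitting probability is at most $Cu^{\zeta-1}\Lambda$. Thus $\Lambda\ge c'u^{1-\zeta}$ with probability at least $c'$.

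The number of blue neighbours of $F$ in $W_u$ is Poisson with mean $(1-\lambda)\Lambda$. So for large $u$, with probability at least $c'/2$, the vertex $o$ reaches $u^{1-2\zeta}$ vertices of $W_u$ inside $B(0,R)\times(1/R,\infty)$.

Apply this, rescaled, to $v$ and $w$ in the disjoint balls $B(x_v,Rr)$ and $B(x_w,Rr)$, for a fixed small $r$. There are two cases.

- If $\delta<2-4\zeta$, there are $u^{2-4\zeta}$ pairs between the two reached sets. Each is an edge with probability at least $c_ru^{-\delta}$.
- If $\delta(1-\gamma)<1-2\zeta$, each of the $u^{1-2\zeta}$ vertices reached from $v$ is adjacent to $w$ with probability at least $c_ru^{-\delta(1-\gamma)}$.

Let $u\to\infty$. In both cases, $v\leftrightarrow w$ via $U\times(r^{-d}/R,\infty)$ with probability at least $(c'/2)^2$. The zero–one law finishes the proof. ∎

## 4. Proof of Theorem 2(a)–(c)

Let $d\ge2$ and $\theta=\theta(\beta)>0$. When $\theta=0$, parts (b) and (c) follow from Lemma 2.3.

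### 4.1 Good cubes and hubs

A dyadic cube $Q$ of *generation* $j$ has side $2^{-j}$. Let $Q^*$ be the concentric open cube with three times the side. Fix $T_0>1$ and $T\ge2^dT_0$.

The *anchors* of $Q$ are the vertices in $Q\times(2^{jd},T_02^{jd}]$. Call $Q$ *good* if it has an anchor, and any two vertices of $Q^*\times(2^{jd},T_02^{(j+1)d}]$ are at distance at most $T$ in $\mathbb G[Q^*\times(2^{jd},T2^{jd}]]$. On the torus, declare cubes of generation less than $3$ bad.

If two good cubes are equal, adjacent, or parent and child, their anchors are within distance $T$.

We use two classical results. A site process with a dependency graph of bounded degree and density close to one dominates a Bernoulli process of density close to one [15]. For $d\ge2$ and $\eta>0$, Bernoulli site percolation of high enough density on $\{1,\dots,n\}^d$ has a cluster of at least $(1-\eta)n^d$ sites, with probability at least $1-Ce^{-cn}$ [16].

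Take $\eta=2^{-d-2}$. Cubes with disjoint $Q^*$ are independent. So there is $p_*=p_*(d)<1$ such that the condition
$$\mathbb P(Q\text{ is good})>p_*\tag{4}$$
has the following consequence. For a cube $P$ of generation $k$, with probability at least $1-Ce^{-c2^i}$, the good cubes of generation $k+i$ inside $P$ have a cluster covering a fraction at least $1-\eta$ of $P$. Call this cluster the *core* $H(P,i)$.

By Theorem 1, (4) holds if first $T_0$ and then $T$ is large. Fix such values.

Let $I(P)$ be the least $i$ such that $H(P,i')$ exists for all $i'\ge i$. Then
$$\mathbb P(I(P)>i)\le Ce^{-c2^i}.\tag{5}$$
The *hub* $h(P)$ is the oldest anchor of $H(P,I(P))$.

The anchors of $H(P,i)$ are within distance $T2^{id}$ of each other. If $P'$ is $P$ or a child of $P$, every core of $P'$ overlaps every core of $P$, since $(1-\eta)2^{-d}>\eta$.

Let $P_j$ be the cube of generation $j$ containing a point $x$. Let $i=\max\{I(P_j),I(P_{j-1})\}$, and pass through the successive cores up to $H(P_j,i)$ and $H(P_{j-1},i)$. This gives a *standard path* from $h(P_j)$ to $h(P_{j-1})$, with
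$$\text{length}\le C\big(2^{dI(P_j)}+2^{dI(P_{j-1})}\big),\qquad\text{birth times}\le T2^{(j+i)d}.\tag{6}$$

For given $k$ and $i$, define the event
$$\mathcal A=\{I(P_j)\le i+k-j\text{ for all }j\le k\},$$
where $j\ge0$ on the torus. By (5), $\mathbb P(\mathcal A)\to1$ as $i\to\infty$, uniformly in $k$.

On $\mathcal A$, the cores $H(P_j,i+k-j)$ all consist of cubes of generation $k+i$, and consecutive ones overlap. So $h(P_k)$ is connected to all their anchors, using birth times in $(2^{kd},T2^{(k+i)d}]$. In $\mathbb R^d$ this gives an infinite component. Thus **(4) alone implies $\theta>0$.**

### 4.2 Continuity

Couple all values of $\beta$ by uniform edge marks. For a fixed $\beta$, the state of each pair of vertices is almost surely constant in a neighbourhood of $\beta$. So the probability in (4) is continuous in $\beta$, and the set $\{\beta:\theta(\beta)>0\}$ is open. Hence $\theta(\beta_c)=0$.

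The function $\theta$ is nondecreasing, and is the infimum of the continuous functions $\theta_n$ of Lemma 2.3. It is therefore right-continuous.

Left-continuity at $\beta>\beta_c$ follows as in [17]. Fix $\beta_0\in(\beta_c,\beta)$. By uniqueness, a vertex percolating at $\beta$ has a finite path to the infinite component at $\beta_0$. This path persists slightly below $\beta$. This proves (a).

### 4.3 The giant

Fix a small $\epsilon>0$, and choose $i$ with $\mathbb P(\mathcal A)\ge1-\epsilon$. Given $t$, let $k$ be the largest integer with $T2^{(k+i+1)d}\le t$. Add a uniform vertex $v$ to $G_t$, and let $x$ be its position.

Let $\mathcal B$ be the event that $v$ is joined to $h(P_k)$ by a path of at most $R$ edges, all of whose vertices are born in $(t/R,t]$ and lie within $R2^{-k}$ of $x$. We claim that, for a suitable $R$, $\mathbb P(\mathcal B)\ge\theta-3\epsilon$ for all large $t$.

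The event $\mathcal B$ is local, so we may work in $\mathbb R^d$. Rescale so that $k=0$. Then $t$ becomes a number $\tau$ in a fixed compact interval. The vertex $v$ is adjacent to $\mathcal C_\tau$ with probability $\theta$, and $h(P_0)\in\mathcal C_\tau$ on $\mathcal A$. For each fixed $\tau$, this gives $\mathbb P(\mathcal B)\ge\theta-2\epsilon$ for large $R$. To get uniformity, use a finite set of values $\tau'$ in the interval that meets every $[(1-\epsilon)\tau,\tau]$. The claim follows. Enlarge $R$ so that also $t/R\le2^{kd}$.

Add a second uniform vertex $w$, and let $\mathcal F$ be the event that $\mathcal A\cap\mathcal B$ holds for both $v$ and $w$. Given the Poisson graph on the torus at all times, these two events are independent and equally likely. By Jensen's inequality,
$$\mathbb P(\mathcal F)\ge(\theta-4\epsilon)^2.$$

On $\mathcal F$, both vertices are connected in $G_t^{1/R}$ to the anchors of $H(P_0,k+i)$, where $P_0$ is the whole torus. Lemma 2.3 now gives
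$$\liminf_{t\to\infty}\mathbb E|C_1(G_t^{1/R})|/t\ge\theta-8\epsilon.$$
Together with the upper bound in that lemma, this proves (b) and (c). It also shows that
$$\mathbb P(v,w\text{ are connected and }\mathcal F\text{ fails})\le8\epsilon+o(1).\tag{7}$$

## 5. Proof of Theorem 2(d)

Adding two uniform vertices changes the law of $G_t$ by $o(1)$ in total variation. By (b), it therefore suffices to study $\operatorname{dist}(v,w)$ on the event that the added vertices $v,w$ are connected. Note that $k=\log t/(d\log2)+O(1)$.

### 5.1 Upper bound

On $\mathcal A$, all standard paths between $h(P_k)$ and $h(P_0)$ lie in $G_t$. Their total length is at most $C\sum_{j=0}^k2^{dI(P_j)}$, and
$$2^{dI(P_j)}\le1+\sum_{n\ge0}2^{d(n+1)}\mathbf 1\{H(P_j,n)\text{ does not exist}\}.$$

For fixed $x$ and $n$, these indicators have a bounded range of dependence in $j$, since the $j$-th involves only birth times in $(2^{(j+n)d},T2^{(j+n)d}]$. Their means are at most $Ce^{-c2^n}$. So the resulting bound on the total length has mean $O(k)$ and standard deviation $O(\sqrt k)$, with constants independent of $\epsilon$.

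Hence $\operatorname{dist}(v,w)\le2R+Ck$ on $\mathcal F$, up to an event of probability $o(1)$. Now use (7) and let $\epsilon\downarrow0$.

### 5.2 Lower bound

We use the two-connection estimate and skeleton decomposition of [2]. Enlarge the graph so that its connection probability is
$$\bar p=\min\{1,(B/(g|x-y|^d))^\delta\}$$
for a large constant $B$. The integral of $\bar p$ over one position is at most $C/g$.

Let $z=(x,s)$ and $z'=(y,u)$ with $s\le u$ and $\bar p(z,z')<1$. Any third point is at distance at least $|x-y|/2$ from one of them. Hence
$$\int_{z''\text{ younger than both}}\bar p(z,z'')\bar p(z'',z')\,dz''\le\frac{Cs^{-\gamma\delta}u^{-\gamma}}{|x-y|^{d\delta}}\int_u^\infty\tau^{-(1-\gamma)(\delta+1)}d\tau\le C\bar p(z,z').\tag{8}$$
The integral converges because $\gamma<\delta/(\delta+1)$.

On a geodesic, every nonconsecutive pair has $\bar p<1$. Consider sequences of $m$ steps from $z$ to $z'$ with this property, whose interior points are younger than both ends. Split such a sequence at its oldest interior point and apply (8) inductively. The integral of $\prod\bar p$ over these sequences is then at most
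$$\mathrm{Cat}_{m-1}C^{m-1}\bar p(z,z')\le(4C)^{m-1}\bar p(z,z'),$$
where $\mathrm{Cat}$ denotes the Catalan numbers.

The *skeleton* of a geodesic consists of the vertices that are older than all earlier vertices, or older than all later ones. Its birth times first decrease and then increase. For a geodesic of length $n$, choosing the skeleton indices and integrating out the other vertices costs a factor $C^n$.

Integrating over positions leaves a factor $C/g$ for each skeleton step. Put $\gamma'=(1+\gamma)/2$. An arm of $l\ge1$ steps from $v$ to the oldest vertex, born at time $s$, contributes at most
$$\frac{C^l}t\int_s^ts_v^{\gamma-1}s^{-\gamma}\frac{\log^{l-1}(s_v/s)}{(l-1)!}\,ds_v\le (C')^l\,t^{\gamma'-1}s^{-\gamma'} .$$
Here we used $y^{l-1}/(l-1)!\le\zeta^{1-l}e^{\zeta y}$ with $\zeta=\gamma'-\gamma$. For $l=0$ the contribution is $1/t$, which obeys the same bound.

Whp no vertex is born before $1/\log t$. The probability that this holds and $\operatorname{dist}(v,w)=n$ is at most
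$$C^nt^{2\gamma'-2}\int_{1/\log t}^\infty s^{-2\gamma'}ds\le C^{n+1}t^{\gamma-1}(\log t)^\gamma .$$
The sum over $n\le c\log t$ tends to zero for small $c$.

### 5.3 The limit under (S)

In $\mathbb R^d$, let $x$ be uniform in $[0,1)^d$. Put $h_j=h(P_j)$ and $X_{j,j'}=\operatorname{dist}_{\mathbb G}(h_j,h_{j'})$.

The scaling that maps $P_1$ onto $P_0$ preserves the law of $(x,\mathbb G)$. It is mixing: events depending on finitely many binary digits of $x$, and on a compact range of birth times, become independent under its iterates. By (5), (6) and Kingman's theorem,
$$X_{0,k}/k\to\kappa:=\inf_m\mathbb EX_{0,m}/m\quad\text{almost surely.}$$

We show that $\operatorname{dist}(v,w)=(2\kappa+o(1))k$. Condition (S) implies the hypothesis of Section 5.2, so it then follows that $\kappa>0$. Couple the torus graph with $\mathbb G$ so that they agree on $B(x,\frac14)\times(0,\infty)$, where $x$ is the position of $v$.

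*Upper bound.* Fix $m$, and divide the generations $0,\dots,k$ into blocks $[j,j+m]$ and a bounded remainder. By scaling, with probability tending to one as $\min(j,k-j)\to\infty$, the two end hubs of a block agree in the two models, and a geodesic of $\mathbb G$ between them lies in $B(x,\frac14)\times(0,t]$.

Use that geodesic when it is available, and standard paths otherwise. By (5), (6) and Cauchy–Schwarz, the standard paths used have expected total length $o(k)$. By the ergodic theorem, on $\mathcal A$ the distance from $h(P_k)$ to $h(P_0)$ in $G_t$ is whp at most $(\mathbb EX_{0,m}/m+o(1))k$. Do the same for $w$, take $m$ large, and use (7).

*Old vertices are close together.* Put $a_t=(\log t)^{d/\sigma}$. We claim that whp every vertex $y$ of $\mathbb G$ in $[-1,2)^d\times(0,a_t]$ satisfies
$$\operatorname{dist}_{\mathbb G}(y,h_0)\le C(\log\log t)^{2d+1}.\tag{9}$$

Take the least $j$ and $n$ with $2^{jd}\ge a_t^2$ and $2^n\ge(\log\log t)^2$. By (5), whp $I(P)\le n$ for all dyadic $P\subset[-1,2)^d$ of generations $0,\dots,j$.

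Let $P$ be the cube of generation $j$ containing $y$. For an edge from $y$ to an anchor of $H(P,n)$, the argument of $\varphi$ is at most $Ca_t^{-\gamma}2^{nd}=o(1)$. The core depends only on vertices born after $a_t$. So, given the core, $y$ misses all its anchors with probability at most $(1-p_0)^{2^{nd}/2}$.

A union bound over $y$, followed by at most $j$ standard paths, joins every $y$ to the hub of a unit cube in $O(j2^{nd})$ steps. The $3^d$ such hubs are at finite mutual distance. This proves (9).

*Lower bound.* By Lemma 2.2 on the torus, whp both of the following hold:

- every edge between vertices born after $a_t$ has length at most $(\log t)^{-2}$;
- every edge with an endpoint born after $a_t$ has length at most $\frac18$.

At the scale of $P_k$, the positions and birth times of the neighbours of $v$ in $G_t$ are tight. Since $\mathbb G$ is connected by Theorem 1, their distances to $h_k$ in $\mathbb G$ are tight too.

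Thus whp every path of length at most $C\log t$ from $v$ to $w$ contains a vertex born before $a_t$. Its initial segment, up to the first such vertex, stays in $B(x,\frac14)$. By (9) and the triangle inequality, this segment has length at least
$$X_{0,k}-o(k)=(\kappa-o(1))k.$$
The same holds for the final segment at $w$, and the two segments share no edge. This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 3

Now $d=1$, and two vertices are adjacent exactly when $|x-y|\le\beta/g(s,u)$. Edges of $\mathbb G(a,b]$ have length at most $\beta/a$.

An edge *covers* the points strictly between the positions of its endpoints. A point covered by no edge is a *cut*. Thus $\pi(T)$ is the probability that $0$ is a cut of $\mathbb G(1,T]$.

The following observation is as in [7, 8].

**Lemma 6.1.** If an interval $J$ contains no cut of $\mathbb G(a,b]$, then all vertices in $J\times(0,a]$ lie in one component of $\mathbb G(0,b]$.

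*Proof.* Suppose an edge covers the position of a vertex $z$, and $z$ is older than the younger endpoint. Then $z$ is adjacent to the older endpoint, since $g$ is nondecreasing. It follows that two edges with interlacing endpoints lie in one component: apply this to the older of the two middle vertices.

Given two vertices of $J\times(0,a]$, take a minimal family of edges of $\mathbb G(a,b]$ covering the closed interval between them. Consecutive edges of the family interlace, and each of the two vertices is adjacent to the family. ∎

### 6.1 The exponent

An edge covering $0$ with one endpoint born by time $T$ and the other after $T$ has its older endpoint in
$$\{(x,s):s\le T,\ |x|\le\beta s^{-\gamma}T^{\gamma-1}\}.$$
This region has area $c_\beta=2\beta/(1-\gamma)$. Independence, scaling and FKG give
$$e^{-c_\beta}\pi(T)\pi(T')\le\pi(TT')\le\pi(T)\pi(T').$$
By Fekete's lemma there is $\alpha=\alpha(\beta)$ with
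$$T^{-\alpha}\le\pi(T)\le e^{c_\beta}T^{-\alpha}\qquad(T\ge1).\tag{10}$$

So $\alpha$ is a locally uniform limit of continuous nondecreasing functions of $\beta$. Taking $T=2$ shows that $\alpha(0+)=0$ and $\alpha(\infty)=\infty$. Once we prove that $\theta>0$ exactly when $\alpha\ge1$, it follows that $0<\beta_c<\infty$ and $\theta(\beta_c)>0$.

### 6.2 If $\alpha<1$, then $\theta=0$

This is a second-moment argument for cuts, similar to one in [7]. Let $\Lambda$ be the Lebesgue measure of the set of cuts of $\mathbb G(1,T]$ in $[1,2]$.

For two points at distance $r$, put $a=\min\{T,\max\{1,3\beta/r\}\}$. The events that they are cuts of $\mathbb G(a,T]$ are independent. So both are cuts of $\mathbb G(1,T]$ with probability at most
$$\pi(a)\pi(T/a)^2\le C\pi(T)^2r^{-\alpha}.$$
Hence $\mathbb P(\Lambda>0)\ge c$, uniformly in $T$.

By FKG, with probability at least $c'$, the cuts have positive measure in both $[1,2]$ and $[-2,-1]$, and the region $\{s\le1,\ |x|\le2+\beta s^{-\gamma}\}$ is empty. On this event, every vertex of $\mathbb G(0,T]$ in $[-1,1]$ lies in a finite component.

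Rescale and let $T\to\infty$. With probability at least $c'$, the graph $\mathbb G(0,1]$ has no infinite component. By ergodicity, $\theta=0$.

### 6.3 Cuts are rare when $\alpha\ge1$

Now $\pi(T)\le C/T$ by (10). The rightmost cut in a closed interval is either its right endpoint or the position of a vertex. The Mecke formula therefore gives
$$\mathbb P\big(\mathbb G(1,T]\text{ has a cut in }[0,\ell]\big)\le(1+\ell T)\pi(T)\le C(T^{-1}+\ell).\tag{11}$$
Let $q(T)$ be this probability for $\ell=1$. It is nonincreasing in $T$.

**Lemma 6.2.** For large $T$, $q(T)\le C\log\log T/\log T$.

*Proof.* Consider the rightmost cut $y$ in $[0,1]$, if there is one. By (11) and the Mecke formula, outside an event of probability $O(T^{-1/4})$, we have $y\le1-T^{-1/2}$, and $y$ is the position of a vertex born after $T^{3/4}$. The interval $(y,y+T^{-1/2}]$ is then covered.

Condition on $0$ being a cut and on the vertices to its left. The vertices to its right then form a Poisson process on a smaller region. So they are dominated by an unconditioned Poisson process on $(0,\infty)\times(0,T]$.

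Let $\psi(s)$ be the probability that the graph on this unconditioned process and an added vertex $(0,s)$ covers $(0,T^{-1/2}]$. By the Mecke formula and $T\pi(T)\le C$,
$$q(T)\le CT^{-1/4}+C\sup_{s>T^{3/4}}\psi(s).\tag{12}$$

To bound $\psi(s)$, let $r$ range over the powers of $4^{-1/(1-\gamma)}$ in $[T^{-3/4},T^{-2/3}]$. There are $n\asymp\log T$ of them. Define
$$S_r=\{(x,u):u\le1/r,\ 0<x\le(3\beta+2)r(ur)^{-\gamma}\},$$
$$V_r=[(\beta+1)r,(3\beta+2)r]\times(1/r,T].$$
The regions $V_r$ are disjoint from each other and from every $S_{r'}$. For the latter, birth times separate them if $r'\ge r$, and positions separate them if $r'<r$.

Let $E_r$ be the event that $\mathbb G(1/r,T]$ has a cut in $[(2\beta+1)r,(2\beta+2)r]$. It depends only on the vertices in $V_r$, and has probability $q(rT)\ge q(T)$.

Suppose $E_r$ occurs and $S_r$ is empty. We check that this cut is not covered in the graph defining $\psi$. The left endpoint of a covering edge is born after $1/r$, because $S_r$ is empty and $s>1/r$. The right endpoint is then also born after $1/r$, since otherwise it would lie in $S_r$. So the edge has length at most $\beta r$. It therefore cannot start at the added vertex, and belongs to $\mathbb G(1/r,T]$, a contradiction.

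Let $N$ count the empty regions $S_r$. They all have the same finite area, so $\mathbb EN=2cn$ for a constant $c>0$. For $r'<r$, the covariance of the two indicators is at most
$$|S_r\cap S_{r'}|\le C(r'/r)^{1-\gamma}.$$
So $\operatorname{Var}N\le Cn$. By Chebyshev's inequality and independence,
$$\psi(s)\le C/n+(1-q(T))^{cn}.$$
With (12), this gives $q(T)\le C/n+Ce^{-cnq(T)}$. Hence $q(T)\le C\log n/n$. ∎

### 6.4 If $\alpha\ge1$, then $\theta>0$

Let $L_k=k^{1/8}$. Let $J_k$ be the maximal subinterval of $(-2^kL_k,2^kL_k)$ that contains $0$ and no cut of $\mathbb G(2^{-k},1]$. It is empty if $0$ is a cut. The intervals $J_k$ increase with $k$.

Suppose $|J_k|<2^kL_k$. After rescaling, $\mathbb G(1,2^k]$ has cuts in both $[-L_k,0]$ and $[0,L_k]$. Put $\eta=k^{-1/4}$. There are two possibilities.

*There is a cut in $[-\eta,\eta]$.* It is a cut of both independent graphs $\mathbb G(1,1/\eta]$ and $\mathbb G(1/\eta,2^k]$. By (11) and Lemma 6.2, this has probability at most
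$$C\eta\,q(\eta2^k)\le Ck^{-5/4}\log k.$$

*There are cuts in both $[-L_k,-\eta]$ and $[\eta,L_k]$.* They are also cuts of $\mathbb G(a,2^k]$, where $a=(\beta+1)/\eta$. Edges of this graph are shorter than $\eta$, so for this graph the two events are independent. The probability is at most
$$\big(\lceil aL_k\rceil\,q(2^k/a)\big)^2\le Ck^{-5/4}\log^2k .$$

Both bounds are summable. Vertices born before $2^{-k}$ are independent of $J_k$. So, given $|J_k|\ge2^kL_k$, the interval $J_k$ contains a vertex born before $2^{-k-1}$ except with probability at most $e^{-L_k/2}$. Call the oldest such vertex $z_k$.

By Borel–Cantelli, $z_k$ exists for all large $k$. Both $z_k$ and $z_{k+1}$ lie in $J_{k+1}\times(0,2^{-k-1}]$, so Lemma 6.1 connects them. Their birth times tend to zero, so $\mathbb G(0,1]$ has an infinite component.

### 6.5 The giant in dimension one

Let $\gamma>0$. By Lemma 2.3 we may assume $\theta>0$. Fix $\epsilon>0$, and choose $k_0$ such that all $z_k$ with $k\ge k_0$ exist with probability at least $1-\epsilon$. By uniqueness, a typical added vertex $v$ at the origin is connected to $z_{k_0}$ within a bounded region with probability at least $\theta-2\epsilon$.

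Rescale $G_t$ to a circle of length $t$, with birth times in $(0,1]$. Choose $k_1$ with $2^{-k_1}t\asymp\sqrt{\log t}$. Then $2^{k_1}L_{k_1}=o(t)$, so the construction up to $k_1$ is the same on the circle as on the line. Thus $v$ is connected to a vertex born before $2^{-k_1}$ with probability at least $\theta-3\epsilon$.

The graph of vertices born after $2^{-k_1}$ has a cut somewhere on the circle with probability $O(\sqrt{\log t}\,q(2^{k_1}))=o(1)$. By Lemma 6.1, whp all vertices born before $2^{-k_1}$ are connected.

As in Section 4.3, two added vertices are therefore connected with probability at least $(\theta-3\epsilon)^2-o(1)$. Lemma 2.3 gives conclusion (b).

### 6.6 The case $\gamma=0$

The vertices born by time $t$ divide the line into gaps. A gap of length $D$ splits at rate $D$, at a uniform point. Call a gap *alive* at time $t\ge1$ if, at every time $u\in[1,t]$, the gap containing it had length greater than $\beta/u$. Let $f(t)$ be the probability that $0$ lies in a gap that is alive.

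If that gap is alive, then $0$ is a cut of $\mathbb G(1,t]$. The converse holds whenever $[-\beta,\beta]\times(0,1]$ is empty. Hence
$$e^{-2\beta}\pi(t)\le f(t)\le\pi(t).$$

Let $a>0$ solve $a+\sqrt a=\beta$. Let $m(t)$ be the expected sum of $D-a/t$ over the alive gaps, per unit length. By stationarity,
$$(1-a/\beta)f(t)\le m(t)\le f(t).$$
An alive gap can die only at a split. So its contribution to $m'(t)$ is
$$\frac a{t^2}+2\int_{\beta/t}^D\Big(z-\frac at\Big)dz-D\Big(D-\frac at\Big)=-\frac{aD}t+\frac{a+2a\beta-\beta^2}{t^2}=-\frac at\Big(D-\frac at\Big),$$
where the last step uses $(\beta-a)^2=a$.

Thus $m(t)=m(1)t^{-a}$, so $\alpha=a$. In particular, $\alpha\ge1$ exactly when $\beta\ge2$. This completes the proof of Theorem 3. ∎
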